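\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aff}{Aff}

\title[Secant defects and toric varieties]{A local Alexander--Hirschowitz theorem and secant defects of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a projective variety has a full osculating space of order $50$ at one point.
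We prove that each of its secant varieties is either a cone or of the expected dimension.
This extends the Alexander--Hirschowitz theorem to Veronese re-embeddings of arbitrary varieties,
in a degree which depends neither on the variety nor on its dimension.
For toric varieties, we deduce combinatorial descriptions of the dimensions of secant varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be an irreducible complex projective variety of dimension $n$.
Its \emph{$r$-th secant variety} $\sigma_r(X)$ is the closure of the union of the linear spans of $r$ points of $X$.
We have $\dim\sigma_r(X)\le\min\{N,r(n+1)-1\}$, and $\sigma_r(X)$ is called \emph{defective} if the inequality is strict.
For a projective variety $Y$ with affine cone $\widehat Y$,
the \emph{vertex} of $Y$ is the linear space of vectors $v$ such that $\widehat Y+\C v=\widehat Y$.
We call $Y$ a \emph{cone} if its vertex is not zero. In particular, linear spaces are cones.

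A finite set $A\subset\Z^n$ defines a toric variety $X_A\subset\PP^{\#A-1}$, parametrized by the monomials $t^u$ with $u\in A$.
Furukawa and Ito \cite{FI} computed the dual defect of $X_A$ from the ways of writing $A$ as a Cayley sum.
In particular, if $X_A$ is dual defective, then $A$ lies on two parallel hyperplanes, and hence on a quadric.
A defective secant variety has a larger dual defect than a join is forced to have,
so it is natural to ask for an analogous description of secant defects.
In this paper, we show that they have only two sources:
an obstruction coming from the matroid of $A$, and subsets of $A$ lying on hypersurfaces of degree at most $50$.
This follows from a theorem which holds for all projective varieties.

Let us review what is known.
Alexander and Hirschowitz \cite{AH1} proved that no secant variety of the Veronese variety $v_d(\PP^n)$ is defective for $d\ge5$.
They obtained the same conclusion for any $X$ embedded by a high power of an ample line bundle,
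with a threshold depending on $X$ and the line bundle \cite{AH2}.
Defective varieties are classified in dimension at most three \cite{CC1,CC2}.
For toric varieties there is a tropical lower bound \cite{Dr},
and there are exact results for Segre--Veronese varieties \cite{GO,ABGO} and for some weighted projective planes \cite{Ro}.
For an arbitrary $X$, \AA dlandsvik \cite{Ad} showed that $\sigma_r(X)$ is not defective if $\sigma_{r+n}(X)$ is not a cone.
Blomenhofer and Casarotti \cite{BC} developed this idea for varieties with a group action.
The method leaves about $n$ values of $r$ undecided.
We decide them under the following local condition.

\begin{defn}
We say that $X$ is \emph{$d$-spanned} if, for some smooth point $x\in X$, the natural map
$H^0(\PP^N,\mathcal O(1))\to\mathcal O_X(1)\otimes\mathcal O_{X,x}/\mathfrak m_x^{d+1}$ is surjective.
It is then surjective for general $x$.
\end{defn}

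Our main result is as follows.

\begin{thm}\label{main}
Let $X\subset\PP^N$ be a $50$-spanned irreducible projective variety of dimension $n$, and let $r\ge1$.
If $\sigma_r(X)$ is not a cone, then
\[
\dim\sigma_r(X)=r(n+1)-1 .
\]
\end{thm}

There is no condition on $n$, $N$ or $r$, and $X$ need not be smooth or linearly normal.
Cones have to be excluded, however large a number we put in place of $50$ (Example \ref{ex_cone}).
We do not determine the best constant.
It is at least $5$, since $\sigma_5(v_4(\PP^2))$ is defective and not a cone.
Our proof gives $9$ when $n$ is large (Remark \ref{rem_9}).

\begin{cor}\label{cor_main}
\begin{enumerate}
\item Let $Y$ be any irreducible projective variety and let $d\ge50$.
Then every defective secant variety of the Veronese re-embedding $v_d(Y)$ is a cone.
\item If $X$ is $50$-spanned and $\widehat X$ is preserved by a group acting linearly and irreducibly on $\C^{N+1}$,
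then no secant variety of $X$ is defective.
This applies to every abelian variety embedded by $|L^{\otimes d}|$ with $L$ ample and $d\ge52$.
\item If $X$ is $50$-spanned and $\sigma_{r+1}(X)$ is not a cone,
then a general point of $\sigma_r(X)$ lies on a unique $(r-1)$-plane spanned by $r$ points of $X$.
\end{enumerate}
\end{cor}

We turn to toric varieties. For $S\subset\Z^n$, let $\Aff(S)\subset\R^n$ be its affine span.
Put $\rho(S)=\dim\Aff(S)+1$ and $\rho(\emptyset)=0$, and define
\[
\mu_r(A)=\min_{S\subset A}\bigl\{\#(A\setminus S)+r\rho(S)\bigr\}.
\]
By the matroid union theorem, this is the largest cardinality of a union of $r$ affinely independent subsets of $A$.
The inequality $\dim\sigma_r(X_A)\le\mu_r(A)-1$ always holds.
See \cite{MST} for the relation between secant varieties and matroid unions.

\begin{thm}\label{toric}
Let $A\subset\Z^n$ be a finite set and let $r\ge1$. Then
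\[
\dim\sigma_r(X_A)=\mu_r(A)-1,
\]
unless there is a non-empty subset $S\subset A$ such that
\begin{itemize}
\item[(a)] $\#(A\setminus S)+r\rho(S)\le\mu_r(A)+\binom n2$,
\item[(b)] $S$ lies on a hypersurface of degree at most $50$ in $\Aff(S)$.
\end{itemize}
\end{thm}

For dilated polytopes, the obvious necessary condition for non-defectivity is therefore sufficient up to an additive term.

\begin{cor}\label{hall}
Let $P$ be an $n$-dimensional lattice polytope, let $A=dP\cap\Z^n$ with $d\ge52$, and put $m=\min\{\#A,r(n+1)\}$. If
\[
\#(A\setminus L)+r(\dim L+1)>m+\tbinom n2
\]
for every non-empty affine subspace $L\subsetneq\R^n$, then $\sigma_r(X_A)$ is not defective.
If the left hand side is less than $m$ for some $L$, then $\sigma_r(X_A)$ is defective.
\end{cor}

We call $A\subset\N^n$ a \emph{lower set} if $u\in A$ and $u'\le u$ coordinatewise imply $u'\in A$ for $u'\in\N^n$.
For such sets we obtain a formula without exceptions.
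For $I\subset\{1,\dots,n\}$, put $A_I=\{u\in A\mid u_i=0\text{ for }i\notin I\}$.

\begin{thm}\label{lower}
Let $A\subset\N^n$ be a finite lower set containing all $u$ with $u_1+\dots+u_n\le52$. Then for every $r\ge 1$,
\[
\dim\sigma_r(X_A)+1=\min\Bigl\{\#A,\ \min_{I\subset\{1,\dots,n\}}\bigl(\#(A\setminus A_I)+r(\#I+1)\bigr)\Bigr\}.
\]
\end{thm}

The left hand side is the number of conditions that $r$ general double points impose on the polynomials with support in $A$.
For instance, Theorem \ref{lower} solves the double point interpolation problem on every weighted projective space
$\PP(1,a_1,\dots,a_n)$ in all degrees at least $52\max a_i$.

\vspace{2mm}
Here is the idea of the proof of Theorem \ref{main}.
As in \cite{FI}, we study the contact locus $\Gamma$ of a general tangent hyperplane,
which is now tangent to $X$ at $r$ general points.
If $\sigma_r(X)$ is defective, the linear span $\Pi$ of $\Gamma$ is small.
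The second fundamental form of the dual variety of $\sigma_r(X)$ is a linear map from $\Pi$ to symmetric matrices,
and it has low rank on $\Gamma$.
Thus many linear forms on $\Gamma$ are products of two sections of a vector bundle.
If both sections vanish to order two at a point, their product vanishes to order four.
This forces the third osculating spaces of $\Gamma$ to be small, contrary to the hypothesis.

These products need not give all linear forms on $\Gamma$.
However, the fundamental forms of all orders together do, because $\sigma_r(X)$ is not a cone.
We therefore apply the argument to a decreasing sequence of linear sections of $\Gamma$.
One case escapes it, namely that $\Gamma$ is a rational normal curve. We exclude this case by bend and break.
The theorem of \cite{AH1} is used to ensure that $r$ is large.

\vspace{2mm}
Section \ref{sec_pre} contains preliminaries.
Section \ref{sec_contact} introduces the contact loci and the fundamental forms,
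and Section \ref{sec_sys} gives two lemmas of linear algebra.
The key proposition is proved in Section \ref{sec_key}.
We prove Theorem \ref{main} and Corollary \ref{cor_main} in Section \ref{sec_proof},
and the results on toric varieties in Section \ref{sec_toric}.

\section{Preliminaries}\label{sec_pre}

\subsection{Notation}
We write $V=\C^{N+1}$, and $T_x\subset V$ for the tangent space of $\widehat X$ at a smooth point $x$.
By Terracini's lemma, the tangent space of $\widehat{\sigma_r(X)}$ at a general point is $T_{x_1}+\dots+T_{x_r}$ with $x_i$ general.
The vertex of $\sigma_r(X)$ is the intersection of these spaces.
For a subspace $E$ of a vector space $U$, we write $(E)$ for the ideal generated by $E$ in $\Sym U$.
Subspaces are \emph{independent} if their sum is direct.

\subsection{General points and jets}
The first lemma is due to \AA dlandsvik \cite{Ad} for tangent spaces. See \cite{BC} for other families of subspaces.

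\begin{lem}\label{lem_ad}
Let $(L_x)$ be an algebraic family of $(m+1)$-dimensional subspaces of $V$ over an irreducible variety.
Assume that no non-zero vector lies in $L_{x_1}+\dots+L_{x_r}$ for all general $x_1,\dots,x_r$.
Then this sum has dimension at least $r(m+1)-\binom m2$ for general $x_i$.
\end{lem}

\begin{proof}
Let $c_s$ be the codimension of $L_y\cap(L_{x_1}+\dots+L_{x_s})$ in $L_y$ for general points.
Suppose that $c_s=c_{s+1}\le m$ for some $s<r$.
Then this intersection is non-zero, and it does not change when one $x_i$ is replaced by another general point.
So for fixed $y$ it is independent of $x_1,\dots,x_s$, contrary to the assumption.
The assumption also gives $c_r\ge1$.
Hence $c_{r-i}\ge\min\{m+1,i+1\}$, and the dimension in question is $c_0+\dots+c_{r-1}$.
\end{proof}

\begin{lem}\label{lem_jets}
Let $X$ be $d$-spanned with $d\ge5$, and let $x_1,\dots,x_r\in X$ be general.
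\begin{itemize}
\item[(i)] If $r(n+1)\le\binom{n+d}n$, then $T_{x_1},\dots,T_{x_r}$ are independent.
\item[(ii)] Let $j\ell\le\min\{r,\binom{n+d-3}n\}$.
For each $i$, let $\zeta_i\subset X$ be any subscheme of length $\ell$ whose ideal contains $\mathfrak m_{x_i}^4$.
Then the union of some $j$ of the $\zeta_i$ imposes $j\ell$ independent conditions on linear forms.
\end{itemize}
\end{lem}

\begin{proof}
In local coordinates $z$ at a suitable point,
there are linear forms restricting to $z^\alpha+O(|z|^{d+1})$ for all $|\alpha|\le d$.
After substituting $\epsilon z$ for $z$ and dividing by $\epsilon^{|\alpha|}$, they converge to $z^\alpha$ as $\epsilon\to0$.
Both assertions are open conditions. For (ii), this is because the $\zeta_i$ vary in a projective scheme.
Hence it is enough to prove them for the polynomials of degree at most $d$ on $\C^n$.

Then (i) is the theorem of \cite{AH1}.
For (ii), suppose that we have chosen fewer than $j$ schemes which impose independent conditions.
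Any $j\ell$ of the points $x_i$ impose independent conditions in degree at most $d-3$.
Hence there is a polynomial of degree at most $d-3$ which vanishes on the chosen schemes but not at some $x_i$.
Its products with the polynomials of degree at most $3$ surject onto $\mathcal O_{\zeta_i}$. So we can add $\zeta_i$.
\end{proof}

\section{Contact loci and fundamental forms}\label{sec_contact}

From here until the end of Subsection \ref{subsec_descent}, we assume that Theorem \ref{main} fails for $X$ and $r$.
We may assume that $X$ spans $\PP^N$.
If $\sigma_{r'}(X)$ is a cone for some $r'<r$, then so is $\sigma_r(X)$.
Hence, taking $r$ minimal, we may assume that $r-1$ general tangent spaces are independent. By Lemma \ref{lem_jets} (i),
\begin{equation}\label{eq_r}
r>\frac1{n+1}\binom{n+50}{n}.
\end{equation}

\subsection{Contact loci}
This subsection is standard (see \cite{CC1,CC3}), but we need it in a precise form.
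Let $\Omega\subset(\widehat X_{sm})^r$ be the open set where $\sum T_{x_i}$ has the maximal dimension, and put $T_i=T_{x_i}$. Then
\[
\cI=\{(x_1,\dots,x_r,F)\in\Omega\times V^\vee\mid F|_{T_i}=0\text{ for all }i\}
\]
is a vector bundle over $\Omega$, on which the symmetric group $\mathfrak S_r$ acts.
Let $Z\subset V^\vee$ be the closure of its image and let $p:\cI\to Z$ be the projection.
Thus $Z$ is the affine cone over the dual variety of $\sigma_r(X)$.
\emph{Since $\sigma_r(X)$ is not a cone, $Z$ spans $V^\vee$.}

We work at a general point of $\cI$.
The function $F|_{\widehat X}$ has a critical point at $x_i$.
Let $h_i$ be its Hessian on $T_i$, and put
\[
K_i=\ker h_i,\qquad g=\dim K_i,\qquad e=n+1-g,\qquad \Pi=K_1+\dots+K_r,\qquad M=V/\Pi .
\]
Note that $x_i\in K_i$. Let $E_i\subset M$ be the image of $T_i$.

\begin{lem}\label{lem_contact}
\begin{itemize}
\item[(i)] We have $T_FZ=M^\vee$ and $T_i\cap\Pi=K_i$. The spaces $E_1,\dots,E_r$ are independent and of dimension $e$.
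\item[(ii)] The fiber of $p$ is locally a product $\Gamma_1\times\dots\times\Gamma_r$,
where $\Gamma_i\subset\widehat X\cap\Pi$ is an irreducible affine cone which is smooth at $x_i$ with tangent space $K_i$.
\item[(iii)] We have $\dim\Pi<rg$ and $2\le g\le n$.
\end{itemize}
\end{lem}

\begin{proof}
A tangent vector $(\dot x_1,\dots,\dot x_r,G)$ of $\cI$ satisfies
\begin{equation}\label{eq_tangent}
G|_{T_i}=-h_i(\dot x_i,\cdot)\quad\text{for all }i.
\end{equation}
The solutions of \eqref{eq_tangent} form a space of dimension at most $\dim\cI$, so they are exactly the tangent vectors.
In particular, every $(\dot x_i)_i\in\bigoplus T_i$ occurs.
By generic smoothness, $T_FZ$ consists of the forms $G$ which vanish on all $K_i$,
and it surjects onto $\bigoplus(T_i/K_i)^\vee$. This gives (i).

The fiber of $p$ is smooth with tangent space $\bigoplus K_i$.
It is open in the $r$-th power of the critical locus of $F|_{\widehat X_{sm}}$.
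The space $\Pi$ is the annihilator of $T_FZ$, so it is constant along the fiber. This gives (ii).

By (i), we have $\dim\Pi+re=\dim\sum T_i<r(n+1)$, that is, $\dim\Pi<rg$.
The $x_i$ are linearly independent since $\sigma_r(X)\ne\PP^N$. Hence $g\ge2$.
Finally, $F\neq0$ vanishes on $\Gamma_i$, so $g\le n$.
\end{proof}

\subsection{Fundamental forms of the dual variety}
We regard $v\in V$ as a function on $Z$. Let $V_k\subset V$ be the space of those $v$ which vanish to order at least $k$ at $F$.
Taking the term of degree $k$ gives the fundamental form (see \cite{GH})
\[
\Phi_k:V_k\to\Sym^kM,\qquad\ker\Phi_k=V_{k+1}.
\]
We have $V_2=\Pi$, and $V_k=0$ for large $k$ because $Z$ spans $V^\vee$. Put $q=\Phi_2$.
All these objects depend only on $F$.

\begin{lem}\label{lem_forms}
\begin{itemize}
\item[(i)] $\Phi_k(K_i\cap V_k)\subset(E_i)$ for all $k\ge2$.
\item[(ii)] $q(x_i)$ lies in $\Sym^2E_i$ and has rank $e$.
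\item[(iii)] $K_i\cap V_{n+2}=0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $G\in M^\vee$ vanish on $E_i$.
By \eqref{eq_tangent}, there is an arc in $\cI$ along which $x_i$ is constant and $\dot F(0)=G$.
For $v\in K_i\cap V_k$ we get $0=F(t)(v)=t^k\Phi_k(v)(G)+O(t^{k+1})$.

(ii) Along any arc in $\cI$, the function $F(t)|_{\widehat X}$ vanishes to order two at $x_i(t)$.
Hence $F(t)(x_i(0))=\frac12t^2h_i(\dot x_i,\dot x_i)+O(t^3)$.
By \eqref{eq_tangent}, $2q(x_i)$ is the inverse of the non-degenerate form induced by $h_i$ on $E_i$.

(iii) By (ii), $\dim K_1\cap V_3\le n-1$.
So it suffices to rule out that $D:=K_1\cap V_k=K_1\cap V_{k+1}\ne0$ for some $k\ge3$.
The space $V_{k+1}$ is the annihilator of the derivatives of order at most $k$ of a parametrization of $Z$.
Hence the derivative of a section of $V_{k+1}$ lies in $V_k$.
If we differentiate a section of $D$ while keeping $x_1$ fixed, the result thus lies in $T_1\cap V_k=D$.
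The general fibers of $\cI\to\widehat X$ are irreducible, so $D$ depends only on $x_1$.

Take a non-zero rational vector field $v$ on $\widehat X$ with values in $D$.
It is not proportional to $x$, since $x_1\notin V_3$.
As $X$ is $2$-spanned, $L_x=T_x+\C\,\partial_vv$ has dimension $n+2$.
We have $F(\partial_vv(x_i))=h_i(v,v)=0$ for general $F$ vanishing on $\sum T_i$.
Therefore $\sum L_{x_i}=\sum T_i$.
Lemma \ref{lem_ad} gives $r(n+2)-\binom{n+1}2<r(n+1)$, which contradicts \eqref{eq_r}.
\end{proof}

\section{Symmetric systems of subspaces}\label{sec_sys}

The $\Gamma_i$ may be distinct from each other.
For this reason we need a version of the argument of Lemma \ref{lem_ad} which uses only the symmetry among the $r$ given points.
Subspaces of $V$ are now understood to vary algebraically over a dense open subset of $\cI$, which we shrink finitely many times.

\begin{defn}
A subspace is \emph{invariant} if it is unchanged by the action of $\mathfrak S_r$ on $\cI$ and is locally constant along the fibers of $p$.
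A \emph{system} is a sequence of subspaces $P_1,\dots,P_r$ which are permuted by $\mathfrak S_r$ in the same way as the $x_i$,
and such that, locally along the fibers of $p$, the space $P_i$ depends only on $x_i$.
We use the same terms in quotients of invariant subspaces.
\end{defn}

For example, the $V_k$ are invariant, and $(K_i)$ and $(E_i)$ are systems.
Since $\cI$ is irreducible, the dimension of a space formed from systems by sums and intersections does not change when we permute the indices.

A \emph{pair of size $(j,s)$} consists of disjoint subsets $J,I\subset\{1,\dots,r\}$ with $\#J=j$ and $\#I=s$.
Given subspaces $P_i$ and $Q_i$, we put
\[
\Sigma(J,I)=\sum_{i\in J}P_i+\sum_{i\in I}Q_i .
\]

\begin{lem}\label{lem_plateau}
Let $(P_i)$ and $(Q_i)$ be systems, put $m=\dim P_i+\dim Q_i$, and let $j,s\geq 0$ satisfy $j+s+2m+3\le r$.
Then there are an integer $0\le t\le m$ and an invariant subspace $\Lambda'$ with the following properties for every pair of size $(j+t,s+t)$:
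\begin{itemize}
\item[(i)] $\Lambda'\subset\Sigma(J,I)$,
\item[(ii)] the images of the summands of $\Sigma(J,I)$ modulo $\Lambda'$ are independent.
\end{itemize}
\end{lem}

\begin{proof}
Say that a pair has \emph{level} $t$ if its size is $(j+t,s+t)$.
For a pair of level $t$ and $i\notin J\cup I$, consider
\[
\dim P_i\cap\Sigma(J,I)+\dim Q_i\cap\Sigma(J,I).
\]
This is a non-decreasing function of $t\in\{0,\dots,m+1\}$ with values in $\{0,\dots,m\}$.
So it takes the same value at some $t$ and $t+1$.

Call two pairs adjacent if one is obtained from the other by replacing an index with an unused one.
Two adjacent pairs of level $t$ which avoid $i$ lie in a pair of level $t+1$ which avoids $i$.
Hence
\[
P_i^0=P_i\cap\Sigma(J,I),\qquad Q_i^0=Q_i\cap\Sigma(J,I)
\]
are the same for all pairs of level $t$ or $t+1$ which avoid $i$. This has the following consequence.
\begin{itemize}
\item[$(*)$] If $\#J\le j+t+1$ and $\#I\le s+t+1$, then in any linear relation among the summands of $\Sigma(J,I)$,
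the terms lie in the corresponding $P_i^0$ or $Q_i^0$.
\end{itemize}
For a pair of level $t$, put $\Lambda'(J,I)=\sum_{i\in J}P_i^0+\sum_{i\in I}Q_i^0$.
By $(*)$, it contains $P_i^0$ and $Q_i^0$ for all $i\notin J\cup I$.
So it is the same for adjacent pairs, and hence for all pairs. Call it $\Lambda'$.
It can be computed without using any one prescribed index, so it is invariant.
Now (i) is clear and (ii) follows from $(*)$.
\end{proof}

\begin{lem}\label{lem_poly}
Let $P_i,Q_i$ be subspaces of a vector space $U$.
Assume that the sum $\Sigma(J_0,I_0)$ is direct for some pair of size $(j+k,s+k)$.
If $f\in\Sym^kU$ lies in the ideal $(\Sigma(J,I))$ for every pair of size $(j,s)$, then $f=0$.
\end{lem}

\begin{proof}
Take a basis of $U$ containing a basis of each summand of $\Sigma(J_0,I_0)$.
A monomial of degree $k$ involves at most $k$ of these summands.
So it does not lie in the monomial ideal $(\Sigma(J,I))$ for some $J\subset J_0$ and $I\subset I_0$ of size $(j,s)$.
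Hence it does not occur in $f$.
\end{proof}

\section{Osculating spaces of contact loci}\label{sec_key}

\begin{defn}
An invariant subspace $\Lambda\subset\Pi$ is \emph{admissible} if $K_i\cap\Lambda\ne0$, and if moreover $\Lambda\ne\Pi$ in the case $g=2$.
\end{defn}

Fix an admissible $\Lambda$. Put $B_i=K_i\cap\Lambda$ and $b=\dim B_i$.
The map $\Gamma_i\to\Pi/\Lambda$ has constant rank near $x_i$.
Hence the germ $Y_i$ of $\Gamma_i\cap(x_i+\Lambda)$ at $x_i$ is smooth with tangent space $B_i$.
Let $O_i$ be the span of the derivatives of orders $1,2,3$ at $x_i$ of a parametrization of $Y_i$.
Then $(B_i)$ and $(O_i)$ are systems, and $B_i\subset O_i\subset\Lambda$.

Let $c-1$ be the dimension of the image of $Y_i$ in $X$.
The third infinitesimal neighborhood of $[x_i]$ in this image has length $\ell=\binom{c+2}3$.
It spans $\C x_i+O_i$, which has dimension $\ell$ because $X$ is $3$-spanned. Put
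\[
a=\dim O_i,\qquad\eta=a-bc .
\]
If $x_i\in\Lambda$, then $\Gamma_i\subset\Lambda$ and so $\Lambda=\Pi$. Thus there are two cases:
\begin{equation}\label{eq_cases}
\begin{array}{llll}
\Lambda=\Pi:& c=b=g,& a=\ell,& \eta=g(g-1)(g-2)/6,\\[1mm]
\Lambda\ne\Pi:& c=b+1\le g,& a=\ell-1,& \eta=b(b^2+5)/6 .
\end{array}
\end{equation}
In both cases $\eta>0$. Put $\tau=\binom{n+3}3$ and $\kappa=(n+1)\tau$. We have
\begin{equation}\label{eq_tau}
a+b+(c+1)e+3\le\tau .
\end{equation}
Indeed, for $n=2$ both sides are $10$.
For $n\ge3$, the left hand side is at most $\binom{g+2}3+g+(g+1)(n+1-g)+3$.
This increases with $g$, and its value at $g=n$ is $\binom{n+2}3+2n+4\le\tau$.

The next proposition says, roughly, that one space $O_i$ contributes no more to spanning $\Lambda$ than $c$ spaces $B_i$ do,
although its dimension is larger by $\eta$.

\begin{prop}\label{key}
Let $j,s\ge0$ satisfy $cj+s+\kappa\le r$.
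Let $\Lambda'\subset\Lambda$ be the subspace given by Lemma \ref{lem_plateau} for $P_i=O_i$, $Q_i=B_i$ and $(j,s)$.
Then $B_i\not\subset\Lambda'$.
\end{prop}

\begin{proof}
Lemma \ref{lem_plateau} applies by \eqref{eq_tau}, since $\kappa\geq3\tau$.
Let $t\le a+b$ be the integer which it provides, and put $j'=j+t$ and $s'=s+t$.
Suppose that $B_i\subset\Lambda'$. Then
\begin{equation}\label{eq_absorb}
B_1\subset\sum_{i\in J}O_i+\sum_{i\in I}B_i\quad\text{for every pair of size }(j',s').
\end{equation}
For $y\in Y_i$, we write $E_y\subset M$ for the value of $E_i$ when $x_i$ is replaced by $y$.

\vspace{2mm}\noindent
\textbf{Step 1.}
We show that $q(B_1)\ne0$. Otherwise, let $k\ge3$ be the largest integer with $B_i\subset V_k$.
By Lemma \ref{lem_forms} (iii), $k\le n+1$.
All tangent spaces of $Y_i$ lie in $V_k$, so $q$ is constant on $Y_i$.
By Lemma \ref{lem_forms} (ii), $E_y=E_i$ for all $y\in Y_i$.
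By Lemma \ref{lem_forms} (i), $\Phi_k$ maps all tangent spaces of $Y_i$ into $(E_i)$. Hence $\Phi_k(O_i)\subset(E_i)$.

The $E_i$ are independent, and $j'+s'+2k\le r$ since $2(n+1)\le\tau$.
Thus \eqref{eq_absorb} and Lemma \ref{lem_poly} with $P_i=Q_i=E_i$ give $\Phi_k(B_1)=0$.
This contradicts the choice of $k$.

\vspace{2mm}\noindent
\textbf{Step 2.}
We construct a strictly decreasing sequence of invariant subspaces $M=U_0\supset U_1\supset\cdots$ ending at $0$.
Suppose that $U_l\ne0$ is given. Put $E_i^l=E_i\cap U_l$ and $e_l=\dim E_i^l$.
Let $D_i^l\subset U_l$ be spanned by the values and first derivatives at $x_i$
of the sections of the vector bundle $(E_y\cap U_l)_{y\in Y_i}$.
Since $E_y$ depends only on $[y]\in X$, we have $\dim D_i^l\le ce_l$.

Apply Lemma \ref{lem_plateau} to the systems $(D_i^l)$, $(E_i^l)$ and the size $(j'+2,s'+2)$.
This is possible by \eqref{eq_tau}. Let $U_{l+1}$ be the resulting subspace.
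If $e_l=0$, then $U_{l+1}=0$. Otherwise, Lemma \ref{lem_plateau} (i) and \eqref{eq_tau} give
\[
\dim U_{l+1}\le e_l\bigl(cj+s+(c+1)(\tau-1)\bigr)<e_lr\le\dim U_l,
\]
where the last inequality holds because $E_1^l,\dots,E_r^l$ are independent. So the sequence strictly decreases.
By construction, it has the following property.
\begin{itemize}
\item[$(**)$] For a pair of size $(j'+2,s'+2)$, the images of $D_i^l$ $(i\in J)$ and $E_i^l$ $(i\in I)$ in $U_l/U_{l+1}$ are independent.
\end{itemize}

\vspace{2mm}\noindent
\textbf{Step 3.}
We regard $\Sym^2M$ as a subspace of $M\otimes M$.
By Step 1, we can choose $l,l'$ with $l+l'$ minimal such that the map induced by $q$,
\[
\bar q:\Pi\to R\otimes R',\qquad R=M/U_{l+1},\quad R'=M/U_{l'+1},
\]
does not vanish on $B_1$. Put $W=U_l/U_{l+1}\subset R$ and $W'=U_{l'}/U_{l'+1}\subset R'$.
By minimality, $\bar q$ maps the tangent spaces of $Y_i$ into $(W\otimes R')\cap(R\otimes W')=W\otimes W'$. Hence
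\begin{equation}\label{eq_const}
\bar q(y)-\bar q(x_i)\in W\otimes W'\quad\text{for }y\in Y_i .
\end{equation}
Let $\bar E_i\subset\bar D_i\subset W$ be the images of $E_i^l\subset D_i^l$,
and define $\bar E_i'\subset\bar D_i'\subset W'$ in the same way from $l'$.

\begin{claim}\label{claim}
We have $\bar q(B_i)\subset\bar E_i\otimes W'+W\otimes\bar E_i'$ and $\bar q(O_i)\subset\bar D_i\otimes W'+W\otimes\bar D_i'$.
\end{claim}

\begin{proof}
Write $x=x_i$. Let $\alpha\in W^\vee$ and $\alpha'\in(W')^\vee$.
In the first case, assume that they vanish on $\bar E_i$ and $\bar E_i'$, and put $\nu=1$.
In the second case, assume that they vanish on $\bar D_i$ and $\bar D_i'$, and put $\nu=2$.
It suffices to show that the function $(\alpha\otimes\alpha')(\bar q(y)-\bar q(x))$ on $Y_i$ vanishes to order at least $2\nu$ at $x$.

The images of the $E_y$ in $R$ form a vector bundle on $Y_i$.
Its intersection with $W$ is the image of $E_y\cap U_l$.
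On the sections of this subbundle, $\alpha$ vanishes to order at least $\nu$ at $x$.
Extend $\alpha$ to a holomorphic family $\alpha_y\in R^\vee$ which kills a complementary subbundle.
Then $\alpha_y$ vanishes to order at least $\nu$ on all sections of $E_y$. Define $\alpha_y'$ similarly.
Since $q(y)\in E_y\otimes E_y$, the function $(\alpha_y\otimes\alpha_y')(\bar q(y))$ has order at least $2\nu$.
By \eqref{eq_const}, it remains to prove the same for $(\alpha_y\otimes\alpha_y')(\bar q(x))$.

Put $\beta_y=\alpha_y-\alpha_x\in(R/W)^\vee$ and $\beta_y'=\alpha_y'-\alpha_x'\in(R'/W')^\vee$.
Write the image of $\bar q(x)$ in $R/W\otimes R'/W'$ as $\sum_k u_k\otimes u_k'$,
where the $u_k$ are linearly independent and so are the $u_k'$.
As $\alpha_x$ and $\alpha_x'$ kill the images of $E_x$, we have
\[
(\alpha_y\otimes\alpha_y')(\bar q(x))=\sum_k\beta_y(u_k)\beta_y'(u_k').
\]
For any $\beta'\in(R'/W')^\vee$, \eqref{eq_const} gives
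\[
\sum_k\beta_y(u_k)\beta'(u_k')=(\alpha_y\otimes\beta')(\bar q(x))=(\alpha_y\otimes\beta')(\bar q(y)),
\]
and the right hand side has order at least $\nu$.
So each $\beta_y(u_k)$ has order at least $\nu$. The same holds for each $\beta_y'(u_k')$, and the claim follows.
\end{proof}

\noindent
\textbf{Step 4.}
We regard $W\otimes W'$ as a subspace of $\Sym^2(W\oplus W')$,
and put $P_i=\bar D_i\oplus\bar D_i'$ and $Q_i=\bar E_i\oplus\bar E_i'$.
By \eqref{eq_absorb} and Claim \ref{claim}, $\bar q(B_1)\subset(\Sigma(J,I))$ for every pair of size $(j',s')$.
By $(**)$ and Lemma \ref{lem_poly}, we get $\bar q(B_1)=0$. This contradicts the choice of $l$ and $l'$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec_proof}

\subsection{Contact curves}
If $g\ge3$, then $\Pi$ is admissible. For $g=2$ we need another starting point.
The appearance of a rational normal curve below should be compared with the results on curves in \cite{CR}.

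\begin{lem}\label{lem_curve}
If $g=2$, there is an admissible $\Lambda$ with $b=1$ and $\dim\Lambda=r-1$.
\end{lem}

\begin{proof}
By the minimality of $r$, the space $H_i=\sum_{k\ne i}K_k$ has dimension $2r-2$.
It does not contain $x_i$, since $\sum_{k\ne i}T_k\neq V$ does not contain a general point of $\widehat X$.
So $\dim\Pi=2r-1$ and $H_i$ is a hyperplane in $\Pi$.
Let $C_i\subset X$ be the curve with affine cone $\Gamma_i$,
and let $x_i',x_i''$ be the derivatives of a local lift of a parametrization of $C_i$.

Suppose that $x_2''\in H_1$. By symmetry, each $H_i$ is then locally constant along the fibers of $p$.
Thus $\Lambda=\bigcap H_i$ is invariant. It has dimension $r-1$, and $K_i\cap\Lambda=K_i\cap H_i$ is one-dimensional, as required.
We now assume that $x_2''\notin H_1$ and derive a contradiction.

\vspace{2mm}\noindent
\textbf{Step 1.}
Let $\pi$ be the projection of $\PP(\Pi)$ from $K_3+\dots+K_r$ to $\PP^2$.
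By our assumption, the images of $C_1$ and $C_2$ are curves of degree at least two.
Choose a linear map $M\to E_1\oplus E_2$ which is the identity on $E_1\oplus E_2$ and zero on the other $E_i$.
Together with $q$, it gives a map $\Pi\to\Sym^2(E_1\oplus E_2)$, which kills $K_3,\dots,K_r$ by Lemma \ref{lem_forms} (i).
Its determinant is a form of degree $2e$ on $\PP^2$.
By Lemma \ref{lem_forms} (ii), this form is non-zero at $x_1+x_2$ and vanishes to order at least $e$ along the images of $C_1$ and $C_2$.
Hence these images are one and the same conic.

\vspace{2mm}\noindent
\textbf{Step 2.}
We show that $C_1\cup C_2$ is mapped birationally to this conic.
Otherwise there is a point $[y]\ne[x_2]$ of $C_1\cup C_2$ with the same image as $[x_2]$.
By generality, $\pi$ is unramified at $[y]$, and we can choose $y$ holomorphically as $x_2,\dots,x_r$ move on their curves.

Let $\lambda\in\Pi^\vee$ be an equation of $H_1$, also depending on $x_2,\dots,x_r$.
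It defines the tangent line of the conic at $\pi([x_2])$, so it kills $y$ and the first derivatives of $y$.
Let $\lambda_i$ be its derivative with respect to $x_i$ for $i\ge2$.
Differentiating $\lambda(y)=\lambda(x_k)=\lambda(x_k')=0$, we get
\[
\lambda_i(y)=\lambda_i(x_k)=0,\qquad\lambda_i(x_k')=-\delta_{ik}\lambda(x_i'')\qquad(k\ge2).
\]
Since $\lambda(x_i'')\ne0$, the forms $\lambda,\lambda_2,\dots,\lambda_r$ are linearly independent,
and their common kernel is $\langle x_2,\dots,x_r\rangle$. So $y=\sum_{i\ge2}\gamma_ix_i$.
Modulo $\langle x_2,\dots,x_r\rangle$, the derivative of $y$ with respect to $x_i$ is $\gamma_ix_i'$.
These classes span a space of dimension at most one, because $[y]$ moves on a curve.
Hence only one $\gamma_i$ is non-zero. It must be $\gamma_2$, which contradicts $[y]\ne[x_2]$.

In particular, $C_1=C_2$. By symmetry, all $C_i$ are equal to one rational curve $C$.

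\vspace{2mm}\noindent
\textbf{Step 3.}
Let $z$ be a coordinate on the normalization of $C$, finite at the $x_i$.
After dividing by a general linear form, we identify $\Pi^\vee$ with a subspace $\mathcal W\subset\C(z)$.
For $i\ge2$, the forms which kill all $K_k$ with $k\ne1,i$ map $C$ birationally to a conic.
So they are spanned by $f_i,zf_i,z^2f_i$ for some $f_i$, and $f_i(x_i)\ne0$.
The $2r-2$ functions $f_i,zf_i$ lie in $\mathcal W\cap z^{-1}\mathcal W$.
They are linearly independent, as their $1$-jets at $x_2,\dots,x_r$ show.
Thus $\mathcal W\cap z^{-1}\mathcal W$ has codimension at most one in $\mathcal W$.
By induction, $\bigcap_{k=0}^{m}z^{-k}\mathcal W$ has codimension at most $m$.
Taking $m=2r-2$, we find $\mathcal W=\langle f,zf,\dots,z^{2r-2}f\rangle$ for some $f$.
Therefore $C$ is a rational normal curve of degree $2r-2$ through $r$ general points of $X$.

\vspace{2mm}\noindent
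\textbf{Step 4.}
Let $\widetilde X\to X$ be a resolution and let $H$ be the pull-back of the hyperplane class.
The strict transforms of the curves $C$ form a covering family of dimension at least $r(n-1)$.
A general member is free, so $-K_{\widetilde X}\cdot C+n-3\ge r(n-1)$.
In particular, $-K_{\widetilde X}\cdot C>(n-1)(r-1)$.
By the bend and break theorem of Miyaoka and Mori \cite[II.5.8]{Ko},
through each point of $C$ there is a rational curve $C'$ with
\[
H\cdot C'\le2n\,\frac{H\cdot C}{-K_{\widetilde X}\cdot C}<\frac{4n}{n-1}\le8 .
\]
On the other hand, a curve through a general point $x$ of a $d$-spanned variety has degree at least $d$,
because some hyperplane section has multiplicity $d$ at $x$ and does not contain the curve. This is a contradiction.
\end{proof}

\subsection{Descent}\label{subsec_descent}

\begin{proof}[Proof of Theorem \ref{main}]
For an admissible $\Lambda$, put
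\[
\varepsilon(\Lambda)=\dim\Lambda-(r-\kappa)b .
\]
Let $w_0=n\kappa=n(n+1)\binom{n+3}3$.
Let $\Lambda_0$ be $\Pi$ if $g\ge3$, and the subspace of Lemma \ref{lem_curve} if $g=2$.
In both cases $\dim\Lambda_0<rb$, so $\varepsilon(\Lambda_0)<w_0$.

\vspace{2mm}\noindent
\textbf{Step 1.}
Let $\Lambda$ be admissible with $\varepsilon(\Lambda)<w$ for some real number $w\ge w_0$.
Put $j=\lceil w/\eta\rceil$ and $s=r-\kappa-cj$, and assume that
\begin{equation}\label{eq_room}
s\ge0,\qquad j\ell\le\min\Bigl\{r,\binom{n+47}n\Bigr\}.
\end{equation}
Take $\Lambda'\subset\Lambda$ as in Proposition \ref{key}, and put $b'=\dim K_i\cap\Lambda'$. By that proposition, $b'<b$.

By Lemma \ref{lem_jets} (ii), some $j$ of the $O_i$ are independent, and by symmetry any $j$ of them are.
If $b'=0$, then Lemma \ref{lem_plateau} (ii) shows that they remain independent after adding $s$ spaces $B_i$ with other indices. This gives
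\[
\dim\Lambda\ge ja+sb=j\eta+(r-\kappa)b\ge w+(r-\kappa)b,
\]
contrary to $\varepsilon(\Lambda)<w$. Hence $0<b'<b$, and $\Lambda'$ is admissible.
Since $B_i\subset O_i$, Lemma \ref{lem_plateau} (ii) also gives $\dim\Lambda/\Lambda'\ge(j+s)(b-b')$. Therefore
\begin{equation}\label{eq_w}
\varepsilon(\Lambda')<w':=w+(c-1)j(b-b').
\end{equation}
We start from $(\Lambda_0,w_0)$ and repeat this construction.
The positive integer $b$ cannot decrease forever.
So we reach a contradiction once we know that \eqref{eq_room} holds at every stage.

\vspace{2mm}\noindent
\textbf{Step 2.}
We bound $w$. We have $\eta\le\tau$, and $\eta\le3$ if $n\le3$. Hence $w_0\ge20\eta$ and $j\le1.05\,w/\eta$.
By \eqref{eq_cases} and \eqref{eq_w},
\[
\frac{w'}w\le1+6.3\,\theta\,(b-b')\le(1+6.3\,\theta)^{b-b'},\qquad
\theta=\begin{cases}1/(g(g-2))&\text{if }\Lambda=\Pi,\\ 1/(b^2+5)&\text{if }\Lambda\ne\Pi.\end{cases}
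\]
If $g=2$, only $w=w_0$ occurs.
If $g=3$, then $w/w_0\le\max\{5.2,\ 3.1\cdot1.7\}<5.75$ at every stage.
Let $g\ge4$. We attach one factor $1+6.3\,\theta$ to each integer $m$ with $b'<m\le b$.
Each $m\in\{2,\dots,g\}$ occurs at most once during the process.
We always have $\theta\le1/8$, and $\theta\le1/(m(m-2))$ if $m\ge5$.
As $\sum_{m\ge5}1/(m(m-2))=7/24$, we obtain
\[
\frac w{w_0}\le\Bigl(1+\frac{6.3}8\Bigr)^3<5.72\ \text{ if }g=4,\qquad
\frac w{w_0}\le5.72\,\exp\Bigl(6.3\cdot\frac7{24}\Bigr)<36\ \text{ in general}.
\]

\vspace{2mm}\noindent
\textbf{Step 3.}
By \eqref{eq_cases}, $\ell/\eta\le10$ if $\Lambda=\Pi$, in which case $n\geq3$ and $w=w_0$. Otherwise $\ell/\eta\le4$.
Hence $j\ell\le R_n$ at every stage, where
\[
R_n=4.2\,w_0\ \ (n=2),\qquad R_n=24.2\,w_0\ \ (n=3,4),\qquad R_n=152\,w_0\ \ (n\ge5).
\]
Since $c\le\ell/2$ and $\kappa\le w_0/2$, we also have $cj+\kappa\le R_n$.
In view of \eqref{eq_r}, condition \eqref{eq_room} now follows from
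\begin{equation}\label{eq_final}
R_n\le\min\Bigl\{\frac1{n+1}\binom{n+50}n,\ \binom{n+47}n\Bigr\}.
\end{equation}
For $n\le5$, the two sides of \eqref{eq_final} are as follows.
\[
\begin{array}{c|cccc}
n&2&3&4&5\\\hline
\text{left}&252&5808&16940&255360\\
\text{right}&442&5856.5&63250.2&579793.5
\end{array}
\]
When $n\ge5$ is replaced by $n+1$, the left hand side is multiplied by $\frac{(n+2)(n+4)}{n(n+1)}\le1+\frac8{n+1}$,
and the right hand side by at least $1+\frac{47}{n+2}$.
So \eqref{eq_final} holds for all $n\geq 2$, and the proof is complete.
\end{proof}

\begin{rem}\label{rem_9}
For a $d$-spanned variety with $d\ge8$, the proof needs only \eqref{eq_final} with $d$ and $d-3$ in place of $50$ and $47$.
For $d=9$, this holds when $18240\,n(n+1)\le(n+4)(n+5)(n+6)$.
Hence Theorem \ref{main} is true for $9$-spanned varieties of dimension at least $18240$.
\end{rem}

\subsection{Proof of Corollary \ref{cor_main}}
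(1) The variety $v_d(Y)$ is $d$-spanned.

(2) The vertex of $\sigma_r(X)$ is a subrepresentation. So $\sigma_r(X)$ is a cone only if it is $\PP^N$.
For an abelian variety, $L^{\otimes d}$ separates $(d-2)$-jets by \cite{BS},
and the theta group acts irreducibly on its sections.

(3) By Theorem \ref{main}, $\dim\sigma_{r+1}(X)=(r+1)(n+1)-1$.
The Gauss map of $X$ is generically finite, since $X$ is $2$-spanned.
Massarenti and Mella \cite[Theorem 1.5]{MM} proved that these two conditions imply the stated uniqueness. \qed

\section{Combinatorial description}\label{sec_toric}

Let $S\subset\Z^n$ be a non-empty finite set.
If we apply a polynomial $f$ in the operators $t_i\partial/\partial t_i$ to $(t^u)_{u\in S}$ and put $t=(1,\dots,1)$, we get $(f(u))_{u\in S}$.
Hence $X_S$ is $d$-spanned if and only if $S$ lies on no hypersurface of degree at most $d$ in $\Aff(S)$.

Put $\delta=\dim\sigma_r(X_A)+1$. For any $S\subset A$, the coordinate projection $\C^A\to\C^S$ shows that
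\begin{equation}\label{eq_upper}
\delta\le\#(A\setminus S)+r\rho(S).
\end{equation}
The vertex of $\sigma_r(X_A)$ is preserved by the torus, so it is $\C^{A\setminus S_r}$ for some $S_r\subset A$.
If $S_r=\emptyset$, then $\delta=\#A$. Otherwise
\[
\widehat{\sigma_r(X_A)}=\C^{A\setminus S_r}\times\widehat{\sigma_r(X_{S_r})},
\]
and $\sigma_r(X_{S_r})$ is not a cone. In this case, Lemma \ref{lem_ad} gives
\begin{equation}\label{eq_lower}
\delta\ge\#(A\setminus S_r)+r\rho(S_r)-\binom{\rho(S_r)-1}2 .
\end{equation}
Moreover, by Theorem \ref{main}, equality holds in \eqref{eq_upper} for $S=S_r$ if $X_{S_r}$ is $50$-spanned.

\begin{proof}[Proof of Theorem \ref{toric}]
By \eqref{eq_upper}, $\delta\le\mu_r(A)$. If $\delta<\mu_r(A)$, then \eqref{eq_upper} is strict for every $S$.
Hence $S_r$ is non-empty and satisfies (b). It satisfies (a) by \eqref{eq_lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hall}]
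The last assertion follows from \eqref{eq_upper}.
Under the hypothesis of the first one, we have $\mu_r(A)=m$.
Suppose that $S$ satisfies (a) and (b) in Theorem \ref{toric}.
The hypothesis and (a) give $\Aff(S)=\R^n$, and then $\#(A\setminus S)\le\binom n2$.
So $A\setminus S$ lies on a quadric, and $A$ lies on a hypersurface of degree at most $52$.
This is impossible, since $A$ contains all sums of $d$ points of an affinely independent set of $n+1$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
The inequality $\le$ follows from \eqref{eq_upper}. For the converse we may assume that $S_r\ne\emptyset$.
Since $A$ is a lower set, the span of the monomials $t^u$ with $u\in A$ is preserved by the translations of $\C^n$.
So the translations act linearly on $\widehat{X_A}$ and preserve the vertex of $\sigma_r(X_A)$.
Hence the span of the $t^u$ with $u\in S_r$ is closed under differentiation, that is, $S_r$ is a lower set.

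Let $I$ be the set of indices of the variables which occur in $S_r$. Then $S_r\subset A_I$ and $\rho(S_r)=\rho(A_I)=\#I+1$.
Comparing \eqref{eq_lower} with \eqref{eq_upper} for $A_I$, we get $\#(A_I\setminus S_r)\le\binom{\#I}2$.
Suppose that some $u\in A_I$ of degree at most $50$ is not in $S_r$.
Then $u+u'\in A_I\setminus S_r$ for all $u'\in A_I$ of degree at most $2$.
There are $\binom{\#I+2}2$ such $u'$, which is a contradiction.
Thus $X_{S_r}$ is $50$-spanned, and
\[
\delta=\#(A\setminus S_r)+r(\#I+1)\ge\#(A\setminus A_I)+r(\#I+1).\qedhere
\]
\end{proof}

\begin{ex}\label{ex_cone}
Fix any $d\geq 2$, and consider
\[
A=\{u\in\N^n\mid u_1+\dots+u_{n-1}+ku_n\le dk\}.
\]
Then $X_A$ is the $d$-th Veronese re-embedding of the cone over $v_k(\PP^{n-1})$, so it is $d$-spanned.
Let $I=\{1,\dots,n-1\}$. As $k\to\infty$,
\[
\frac{\#(A\setminus A_I)}{\#A}\longrightarrow\frac{1^{n-1}+\dots+(d-1)^{n-1}}{1^{n-1}+\dots+d^{n-1}},
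\]
and the limit is less than $1/(n+2)$ for large $n$.
Take such an $n$, a large $k$, and $r=\#(A\setminus A_I)+1$.
By \eqref{eq_upper}, $\delta\le r(n+1)-1<\#A$, so $\sigma_r(X_A)$ is defective.
Hence no bound on $d$ independent of $n$ can rule out the cones in Theorem \ref{main}.
For $d\ge52$, Theorem \ref{lower} gives the dimensions of all secant varieties of this $X_A$.
\end{ex}

\end{document}
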